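\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\intercal}
\newcommand{\eps}{\varepsilon}
\newcommand{\case}[1]{\medskip\noindent\textbf{Case #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}

\title[Two-distance sets and Galois conjugates]{Spherical two-distance sets\\ and Galois conjugates of top eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

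\begin{document}

\begin{abstract}
Let $N_{\alpha,\beta}(d)$ be the largest size of a set of unit vectors in $\R^d$ with inner products in $\{\alpha,\beta\}$, where $\beta<0\le\alpha$. Put $\lambda=(1-\alpha)/(\alpha-\beta)$ and $p=\lfloor-\alpha/\beta\rfloor+1$. For $\lambda\ge\max\{9,4p\}$ we show that $N_{\alpha,\beta}(d)-d$ grows linearly if $\lambda$ is a totally real algebraic integer with all conjugates in $[-\max\{1,p-1\}\lambda,\lambda]$, and is $o(d)$ otherwise. In this range, this proves one of the two cases of a conjecture of Jiang, Tidor, Yao, Zhang and Zhao. It also shows that every totally real algebraic integer $\lambda\ge9$ with no conjugate of larger absolute value is the spectral radius of a graph.

As for the other case of the conjecture, we prove that $N_{\alpha,\beta}(d)=p^2d/(2p-1)+O(1)$ for $\lambda=2$ and all $p\ge3$, and that for large $\lambda$ the prediction can be wrong by an arbitrarily large factor.
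\end{abstract}

\maketitle

\section{Introduction}

Fix $-1\le\beta<0\le\alpha<1$. A \emph{spherical $\{\alpha,\beta\}$-code} is a set of unit vectors in which any two have inner product $\alpha$ or $\beta$, and $N_{\alpha,\beta}(d)$ is the largest size of such a code in $\R^d$. Bukh~\cite{B16} showed that $N_{\alpha,\beta}(d)$ is linear in $d$, and Balla, Dr\"axler, Keevash and Sudakov~\cite{BDKS18} improved the constant. For equiangular lines, where $\alpha=-\beta$, the constant was found by Jiang, Tidor, Yao, Zhang and Zhao~\cite{JTYZZ21}, following Jiang and Polyanskii~\cite{JP20}. In~\cite{JTYZZ23} they took up general $\alpha$ and $\beta$, using the first two of the parameters
\[
\lambda=\frac{1-\alpha}{\alpha-\beta},\qquad p=\left\lfloor-\frac\alpha\beta\right\rfloor+1,\qquad q=\max\{1,p-1\}.
\]
We keep this notation throughout.

\begin{definition}
For a signed graph $G^\pm$, let $A_{G^\pm}$ be its signed adjacency matrix, $\lambda_1(G^\pm)$ the largest eigenvalue, and $\mult(\lambda,G^\pm)$ the multiplicity of $\lambda$. Write $\chi(G^\pm)\le p$ if the vertices can be given $p$ colors so that positive edges join equal colors and negative edges join different colors. Set
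\[
k_p(\lambda)=\inf\left\{\frac{|G^\pm|}{\mult(\lambda,G^\pm)}:\chi(G^\pm)\le p,\ \lambda_1(G^\pm)=\lambda\right\},
\]
with $\inf\varnothing=\infty$. For $p\le2$ this equals $k(\lambda)$, the least order of a graph with spectral radius $\lambda$.
\end{definition}

\begin{conjecture}[{\cite[Conjecture 1.11]{JTYZZ23}}]\label{conj}
As $d\to\infty$, the ratio $N_{\alpha,\beta}(d)/d$ tends to $k_p(\lambda)/(k_p(\lambda)-1)$ if $k_p(\lambda)<\infty$, and to $1$ if $k_p(\lambda)=\infty$.
\end{conjecture}

The predicted value is always a lower bound \cite[Proposition 2.2]{JTYZZ23}. The main theorem of \cite{JTYZZ23} proves the conjecture for $p\le2$, and for $\lambda\in\{1,\sqrt2,\sqrt3\}$, where it also evaluates $k_p(\lambda)$. The evaluation of $k_p(2)$ for $p\ge3$ is posed there as an open problem. Jiang and Polyanskii later treated all small $\lambda$.

\begin{theorem}[\cite{JP25}]\label{thm:jp}
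If $\lambda<\lambda^*\approx2.01980$, then $N_{\alpha,\beta}(d)$ differs by $O_{\alpha,\beta}(1)$ from $d$ times the limit predicted by Conjecture~\ref{conj}.
\end{theorem}

Their proof rests on a finite forbidden subgraph characterization, and Jiang and Wang~\cite{JW25} showed that for $p\ge3$ the coloring condition does not extend such characterizations past $\lambda^*$. For large $\lambda$, it has not even been clear which case of the conjecture one is in. No procedure for deciding whether $k(\lambda)<\infty$ was known in \cite[Section 4]{JTYZZ23}, so the following question is of interest already for equiangular lines.

\begin{problem}\label{prob}
For which $\alpha$ and $\beta$ is $N_{\alpha,\beta}(d)=d+o(d)$?
\end{problem}

Call $\lambda$ \emph{$p$-admissible} if it is a totally real algebraic integer whose conjugates all lie in $[-q\lambda,\lambda]$. Our main theorem answers Problem~\ref{prob} for every $p$ and all large $\lambda$, and evaluates $k_p(2)$.

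\begin{theorem}\label{thm:main}
Fix $-1\le\beta<0\le\alpha<1$.
\begin{enumerate}[label=(\alph*)]
\item\label{a} If $\lambda$ is not $p$-admissible, then $k_p(\lambda)=\infty$ and $N_{\alpha,\beta}(d)=d+o(d)$.
\item\label{b} Suppose that $\lambda\ge9$ is $p$-admissible, and that either $\lambda\ge4p$ or every conjugate of $\lambda$ is at least $-q(\lambda-5)$. Then $k_p(\lambda)<\infty$ and $\liminf_{d\to\infty}N_{\alpha,\beta}(d)/d>1$.
\item\label{c} If $\lambda=2$ and $p\ge3$, then $k_p(2)=p^2/(p-1)^2$ and $N_{\alpha,\beta}(d)=p^2d/(2p-1)+O_{\alpha,\beta}(1)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:dich}
For $\lambda\ge\max\{9,4p\}$, the following are equivalent: $N_{\alpha,\beta}(d)=d+o(d)$; $k_p(\lambda)=\infty$; $\lambda$ is not $p$-admissible. In particular, the second case of Conjecture~\ref{conj} holds in this range.
\end{corollary}

For a given ratio $\alpha/\beta$, this covers all $\beta$ close enough to $0$. Taking $p=2$ solves an inverse eigenvalue problem for ordinary graphs.

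\begin{corollary}\label{cor:radius}
A real number $\lambda\ge9$ is the spectral radius of a graph if and only if it is a totally real algebraic integer with no conjugate of larger absolute value.
\end{corollary}

Hence $k(\lambda)$ is computable for algebraic $\lambda\ge9$, and so is $\lim_{d\to\infty} N_{\alpha,-\alpha}(d)/d$ for algebraic $\alpha\le1/19$. The closest earlier results are due to Lind~\cite{L84}, who characterized the spectral radii of directed graphs, and to Estes~\cite{E92} and Salez~\cite{S15}, who realized every totally real algebraic integer as some eigenvalue of a graph and of a tree. A lower bound on $\lambda$ is needed in Corollary~\ref{cor:radius}, since $\tau^{1/2}+\tau^{-1/2}$ is not the spectral radius of a graph for certain small Salem numbers $\tau$ (see \cite{MS05}).

One would like to strengthen Corollary~\ref{cor:dich} to the full conjecture. This is impossible, even up to a constant factor.

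\begin{theorem}\label{thm:large}
For all $C,\eps>0$ there are $\alpha,\beta$ with $\lambda\ge\max\{9,4p\}$ such that the limit predicted by Conjecture~\ref{conj} is less than $1+\eps$, while $\liminf_{d\to\infty}N_{\alpha,\beta}(d)/d>C$.
\end{theorem}

\begin{remark}
We leave the second case of Conjecture~\ref{conj} open in two ranges, both with $p\ge3$ and $\lambda$ being $p$-admissible. One is $\lambda^*\le\lambda<9$. In the other, $p>\lambda/4$ and the least conjugate of $\lambda$ lies in $[-q\lambda,-q(\lambda-5))$. We have not tried to optimize the constant $9$.
\end{remark}

Most of the work goes into Theorem~\ref{thm:main}\ref{b}, where we construct the eigenvector before the graph. There are three steps.
\begin{itemize}
\item For each conjugate of $\lambda$ we build a signed graph that resonates at that conjugate. This reduces the task to an unsigned problem over a number field (Section~\ref{sec:rooted}).
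\item We solve a continuous version of that problem at each real embedding (Section~\ref{sec:stars}).
\item We restrict the continuous solution to a lattice and correct the error exactly (Section~\ref{sec:lattice}).
\end{itemize}
Part~\ref{a} is proved in Section~\ref{sec:conj}, part~\ref{c} in Section~\ref{sec:root}, and Theorem~\ref{thm:large} in Section~\ref{sec:large}.

\section{Conjugate eigenvalue argument}\label{sec:conj}

Conjugate eigenvalues of an integer matrix have equal multiplicities, a fact also exploited in \cite{JP20,JTYZZ23}. We combine it with the next two statements.

\begin{theorem}[{\cite[Theorem 5.3]{JTYZZ23}}]\label{thm:forb}
Let $\mathcal H$ be a finite family of signed graphs, each with largest eigenvalue above $\lambda$. Then $N_{\alpha,\beta}(d)\le d+\mult(\lambda,G^\pm)+O_{\alpha,\beta,\mathcal H}(1)$ for some $G^\pm$ that has at most $N_{\alpha,\beta}(d)$ vertices, satisfies $\chi(G^\pm)\le p$, and has no induced subgraph in $\mathcal H$.
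\end{theorem}

\begin{lemma}\label{lem:range}
If $\chi(G^\pm)\le p$ and $\lambda_1(G^\pm)\le\lambda$, then the underlying graph $G$ has spectral radius at most $q\lambda$. In particular the spectrum of $G^\pm$ lies in $[-q\lambda,\lambda]$.
\end{lemma}

\begin{proof}
Any two color classes induce a signed graph cospectral with its underlying graph, as one sees by negating the coordinates of one class. This settles $p\le2$. For $p\ge3$, let $x\ge0$ have restrictions $x_i$ to the classes. Then $x^\T A_Gx\le\sum_{i<j}\lambda(|x_i|^2+|x_j|^2)=q\lambda|x|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{a}]
Lemma~\ref{lem:range} gives $k_p(\lambda)=\infty$, and a simplex gives $N_{\alpha,\beta}(d)\ge d$. If $\lambda$ is not a totally real algebraic integer, the multiplicity in Theorem~\ref{thm:forb} is zero and we are done. Otherwise write $[-q\lambda,\lambda]=[c-\rho,c+\rho]$ and take a conjugate $\theta$ with $|\theta-c|>\rho$.

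Fix $m$, and let $\mathcal H$ consist of all signed graphs with at most $L$ vertices and $\lambda_1>\lambda$, where $L$ is large. Take $G^\pm$ from Theorem~\ref{thm:forb}. No vertex has more than $\lambda^2$ neighbors in one color class, as these would give a $2$-colored member of $\mathcal H$. So the degrees are at most $p\lambda^2$, and we may assume that balls of radius $m$ have at most $L$ vertices. By Lemma~\ref{lem:range} applied to these balls, each diagonal entry of $(A_{G^\pm}-cI)^{2m}$ is at most $\rho^{2m}$. Taking the trace gives
\[
\mult(\lambda,G^\pm)=\mult(\theta,G^\pm)\le(\rho/|\theta-c|)^{2m}N_{\alpha,\beta}(d).
\]
As $m$ is arbitrary, $N_{\alpha,\beta}(d)\le d+o(d)$.
\end{proof}

\section{Rooted signed graphs and their resolvents}\label{sec:rooted}

In this section we deduce Theorem~\ref{thm:main}\ref{b} from the following result, which is proved in Sections~\ref{sec:stars} and~\ref{sec:lattice}.

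\begin{theorem}\label{thm:lg}
Let $K\subset\R$ be a totally real number field whose embeddings other than the identity are $\sigma_1,\dots,\sigma_n$, with $n\ge1$. Let $\mu_0,\dots,\mu_n\in K\cap[20,23]$. Suppose that $\mu_0$ is an algebraic integer and that $|\sigma_r(\mu_r)|<1$ for $1\le r\le n$. Then there is a nonempty finite graph $\Gamma$ of maximum degree at most $50$, with a type $i(v)\in\{0,\dots,n\}$ and a number $x_v>0$ at each vertex $v$, such that
\[
\mu_{i(v)}x_v=\sum_{u\sim v}x_u\qquad\text{for all }v.
\]
\end{theorem}

For a signed graph $H$ with root $o$, let $g_H(x)=((xI-A_H)^{-1})_{oo}\in\Q(x)$. This function is odd when $H$ is a tree. If $H$ is formed by joining a new root to the roots of $H_1,\dots,H_k$, then
\begin{equation}\label{eq:rec}
g_H(x)=\frac1{x-g_{H_1}(x)-\dots-g_{H_k}(x)}.
\end{equation}
Moreover, if $x>\lambda_1(H_j)$ for all $j$ and the denominator is positive, then $x>\lambda_1(H)$. Both facts follow by taking a Schur complement. Edges are positive unless stated otherwise. For $|x|>2$, let $a(x)$ be the root of $z^2-xz+1$ in $(-1,1)$.

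\begin{lemma}\label{lem:tree}
Let $t\ge3$ and $w\in\R\setminus\{a(t)\}$. There are rooted trees $T_m$ with $g_{T_m}(t)\to w$, $\limsup\lambda_1(T_m)\le t$, and $g_{T_m}(x)\to a(x)$ whenever $|x|>t$.
\end{lemma}

\begin{proof}
We begin with caterpillars, as in Shearer~\cite{S89}. Given $z_0\ge1/2$, choose successively integers $k_j\ge0$ such that $z_{j+1}=t-1/z_j-k_j/t$ lies in $[0.5,0.9]$. This is possible since $t-1/z_j\ge1$ and $1/t<0.4$. The map $\phi_j(z)=1/(t-k_j/t-z)$ sends $z_{j+1}$ to $z_j$, and sends $[0,z_{j+1}]$ into $(0,z_j]$ with derivative at most $z_j^2$. So $\phi_0\circ\dots\circ\phi_j(0)\to z_0$. By \eqref{eq:rec}, every $z_0\ge1/2$ is therefore a limit of values $g_T(t)$ with $T$ a tree and $\lambda_1(T)<t$.

The M\"obius map $\phi(z)=1/(t-z)$ has attracting fixed point $a(t)$, and $\phi^{-m}(w)\to1/a(t)>1$. For large $m$, pick a tree $T_m'$ with $\lambda_1(T_m')<t$ such that $g_{T'_m}(t)$ is within $1/m$ of $\phi^{-m}(w)$ and $\phi^m(g_{T'_m}(t))$ is within $1/m$ of $w$. Attach a path of $m$ new vertices to its root, and root the resulting tree $T_m$ at the far end. Then $g_{T_m}(t)\to w$.

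For $x>t$ and large $m$ we have $0<g_{T_m'}(x)<g_{T_m'}(t)<1/a(x)$. Since $z\mapsto1/(x-z)$ preserves $(0,1/a(x))$, we get $\lambda_1(T_m)<x$. Finally, the first $m$ terms of the series $g_{T_m}(x)=\sum_j(A_{T_m}^j)_{oo}x^{-j-1}$ are those of a one-way infinite path, whose series sums to $a(x)$.
\end{proof}

\begin{lemma}\label{lem:gadget}
Under the hypotheses of Theorem~\ref{thm:main}\ref{b}, let $\theta\in(-q\lambda,\lambda)$ be a conjugate of $\lambda$. The values $g_H(\theta)$, over rooted signed graphs with $\chi(H)\le p$, $\lambda_1(H)<\lambda$ and $g_H(\lambda)\le2/\lambda$, are dense in $\R$. If $|\theta|<\lambda$, trees suffice.
\end{lemma}

\begin{proof}
It is enough to achieve $g_H(\lambda)\le1$, since we can then add a pendant vertex as a new root.

\case{$|\theta|<3$} Complete ternary trees have $\lambda_1<2\sqrt3$, and so $g(\lambda)\le1$. Their values at $\theta$ form a forward orbit of $z\mapsto1/(\theta-3z)$. Since $\theta^2<12$, this map is conjugate to a rotation of the real projective line. It has infinite order, because its Galois conjugate $z\mapsto1/(\lambda-3z)$ is hyperbolic. So the orbit is dense.

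\case{$3\le|\theta|<\lambda$} Apply Lemma~\ref{lem:tree} with $t=|\theta|$.

\case{$\theta\le-\lambda$} We take $A_H=A_{T_m}\otimes P+I\otimes Z$ for commuting symmetric matrices $P,Z$, with the root of $H$ above the root of $T_m$. In a common eigenbasis, $A_H$ splits into blocks $\pi A_{T_m}+\zeta I$, and $g_H(x)$ is a fixed convex combination of the functions $|\pi|^{-1}g_{T_m}((x-\zeta)/|\pi|)$. Suppose that for some $t\in[3,4)$ all blocks satisfy
\begin{equation}\label{eq:blocks}
|\pi|\ge1,\qquad \zeta+|\pi|t<\lambda,\qquad\zeta-|\pi|t\ge\theta,
\end{equation}
with equality in the last condition for the all-ones eigenvector and no other. Take $T_m$ from Lemma~\ref{lem:tree}. For large $m$ we then have $\lambda_1(H)<\lambda$ and $g_H(\lambda)\le1$, while $g_H(\theta)$ tends to a nonconstant affine function of $w$. So it remains to choose $P$ and $Z$.

If $\lambda\ge4p$, write $-\theta/q=b+t$ with $b$ a positive integer, and take
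\[
P=-(J_p-I_p)\otimes I_b,\qquad Z=-(J_p-I_p)\otimes J_b.
\]
Then $H$ is all-negative and $p$-partite. The pairs $(\pi,\zeta)$ are among $(-q,-qb)$, $(-q,0)$, $(1,b)$ and $(1,0)$. They satisfy \eqref{eq:blocks} because $qt<\lambda\le-\theta$ and $b+t<\lambda$.

If $\theta\ge-q(\lambda-5)$, write $-\theta=b_1+\dots+b_r+t$ with integers $1\le b_j\le q$ and $r<\lambda-4$. Let $P=I$, and let $-Z$ be the adjacency matrix of $K_{b_1+1}\mathbin\square\cdots\mathbin\square K_{b_r+1}$. The sum of the clique coordinates modulo $p$ is a valid coloring of $H$. The eigenvalues $\zeta$ lie in $[-\sum b_j,r]$, and the least is simple, so \eqref{eq:blocks} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{b}]
By \cite[Proposition 2.2]{JTYZZ23} it suffices to show that $k_p(\lambda)<\infty$. Let $K=\Q(\lambda^2)$ if $p\le2$, and $K=\Q(\lambda)$ otherwise. If $K=\Q$, the star with $\lambda^2$ leaves has top eigenvalue $\lambda$. If not, each $\sigma_r$ is induced by a map $\lambda\mapsto\theta_r$ with $\theta_r\in(-q\lambda,\lambda)$. Here, for $p\ge3$, we use that $-q\lambda$ and $\lambda$ have different norms and so are not conjugate.

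Put $c=\lfloor\lambda^2\rfloor-22>50$ and $\mu_0=\lambda^2-c$. By Lemma~\ref{lem:gadget} we can choose $H_r$ such that
\[
\mu_r=\mu_0-\lambda g_{H_r}(\lambda)\in[20,23]\qquad\text{and}\qquad|\theta_r^2-c-\theta_rg_{H_r}(\theta_r)|<1.
\]
For $p\le2$ we take $H_r$ to be a tree, so that $\mu_r\in K$ in all cases. Let $\Gamma$ be given by Theorem~\ref{thm:lg}. Subdivide each edge once, give each original vertex $v$ exactly $c-\deg v$ pendant leaves, and, if $i(v)\ne0$, join $v$ to the root of its own copy of $H_{i(v)}$. The resulting signed graph has $\chi(G^\pm)\le p$.

The matrix $\lambda I-A_{G^\pm}$ is positive definite on the new vertices, and its Schur complement on $V(\Gamma)$ is $\lambda^{-1}(\operatorname{diag}(\mu_{i(v)})-A_\Gamma)$. This matrix has a positive null vector, so it is positive semidefinite by the Perron--Frobenius theorem. Hence $\lambda_1(G^\pm)=\lambda$.
\end{proof}

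\section{Balanced distributions of stars}\label{sec:stars}

Assume the hypotheses of Theorem~\ref{thm:lg}. We shall assemble $\Gamma$ from stars, each recording the value $x$ at a vertex and the values $y_j$ at its neighbors. The stars fit together if every pair $(x,y)$ occurs as often as $(y,x)$. We first achieve this balance over the reals.

Read types modulo $n+1$. For each type $i$ there are four \emph{labels} $i^+,i^-,i^\circ,i^*$, which \emph{point} from $i$ to $i+1,i-1,i,i$ respectively. Each label $\ell$ has a reverse $\bar\ell$: the labels $i^+$ and $(i+1)^-$ are reverses of each other, while $i^\circ$ and $i^*$ are their own reverses.

A \emph{shape} $\tau$ of type $i$ is a list of $m=12+k\le50$ slots. Four slots carry each of $i^+,i^-,i^\circ$, and $k\ge0$ \emph{free} slots carry $i^*$. For each $(i,k)$ we fix one such list in which the first and last slots are not free. Let
\[
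V_\tau=\{(x,y_1,\dots,y_m)\in\R^{1+m}:\mu_ix=y_1+\dots+y_m\},
\]
and define $V_\tau^r$ in the same way with $\sigma_r(\mu_i)$ in place of $\mu_i$.

\begin{lemma}\label{lem:six}
A random variable $X$ with $\E X=0$ and $|X|\le2$ is, on a larger probability space, a sum of six variables that are each uniform on $[-1,1]$.
\end{lemma}

\begin{proof}
Take $U_1$ uniform on $[-1,1]$ and independent of $X$. Choose $N\in\{-1,0,1\}$ with $U_2=X-U_1-2N\in[-1,1]$. Then $U_2$ is uniform, so $\E N=0$ and $N$ is symmetric. Let $V$ be independent and uniform on $[0,1]$. Set $(U_3,U_4)=(NV,N-NV)$ if $N\ne0$, and $(U_3,U_4)=(2V-1,1-2V)$ otherwise. Both are uniform on $[-1,1]$, and $X=U_1+U_2+2U_3+2U_4$.
\end{proof}

\begin{lemma}\label{lem:real}
Let $\mathcal I=(3.96,9.04)$. There are smooth functions $f_\tau\ge0$ on $V_\tau$, vanishing outside $\mathcal I^{1+m}$, and a number $\delta>0$ with the following properties.
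\begin{enumerate}[label=(\roman*)]
\item\label{bal} Let $\pi_\ell$ be the sum of the $(x,y_j)$-marginals of $f_\tau$ over all shapes $\tau$ and slots $j$ with label $\ell$. Then $\pi_\ell(x,y)=\pi_{\bar\ell}(y,x)$.
\item\label{win} For every label $\ell$ and all $a,b\in\mathcal I$, there are a shape $\tau$ and a slot $j$ with label $\ell$ such that $f_\tau>0$ on some ball of radius $\delta$ in the fiber $V_\tau\cap\{x=a,\ y_j=b\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ have a smooth density that is positive exactly on $(-0.01,0.01)$. Let $U$ be uniform on $[4,9]$, and let each of $\eps,\eps'$ be a difference of two copies of $\xi$, with all of these variables independent. Put $Y=U+\eps'$. The density $\psi$ of $Y+\eps$ is smooth, is positive exactly on $\mathcal I$, and has mean $6.5$.

Fix a type $i$ and write $\mu=\mu_i$. Let $Z$ be independent of $\eps$ and have the law of $U+\eps'$ after reweighting by the positive factor $\mu(U+2\eps')-78$. Both $Y$ and $Z$ have support $[3.98,9.02]$. By the symmetry between $\eps$ and $\eps'$, the density $\psi^*$ of $Z+\eps$ is proportional to $(\mu x-78)\psi(x)$.

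We first split any given $S\in[79,208]$ into random parts. Let $t=S-78$, and draw independent copies $Z_1,Z_2,\dots$ of $Z$. The first partial sum above $t-10$, possibly the empty one, lies in $(t-10,t]$. The first one above $t$ lies in $(t,t+10)$. Choosing between these two stopping rules with a suitable coin gives a stopping time $k\le35$ such that $X=t-Z_1-\dots-Z_k$ satisfies $\E X=0$ and $|X|\le10$.

Apply Lemma~\ref{lem:six} to $X/5$ and use each summand twice. After rescaling, this writes $78+X$ as a sum of twelve copies of $U$. Add an independent $\eps'$ to six of them and subtract it from the other six. Place these twelve numbers in the non-free slots and $Z_1,\dots,Z_k$ in the free slots. We obtain a random shape and a vector $(Y_1,\dots,Y_m)$ with sum $S$. Call its law $\nu_S$; it depends measurably on $S$. Each non-free coordinate has the law of $Y$. By Wald's identity, the expected counting measure of the free coordinates is $\E k>0$ times the law of $Z$.

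Next we smooth. Draw $x$ from $\psi$ and independent copies $\xi_0,\xi_*$ of $\xi$. Draw $(Y_j)$ from $\nu_S$ with $S=\mu x-\xi_*+\xi_0$, which lies in $[79,208]$. With $\xi_m=\xi_*$ and fresh copies $\xi_1,\dots,\xi_{m-1}$, set
\begin{equation}\label{eq:noise}
y_j=Y_j+\xi_j-\xi_{j-1}.
\end{equation}
Then $\sum y_j=\mu x$. Let $\nu^\tau$ be the part of $\int_{79}^{208}\nu_S\,dS$ with shape $\tau$, and let $\eta$ be the density of $(\xi_j-\xi_{j-1})_j$ on $\R^m$ for independent $\xi_j$. In the coordinates $y$, the outcomes of shape $\tau$ have density
\[
f_\tau=\mu^{-1}\psi(x)\,(\nu^\tau*\eta)(y),
\]
which is smooth because $\psi$ and $\eta$ are.

For a non-free slot, $Y_j$ is independent of $x$ and of the noise in \eqref{eq:noise}, so $(x,y_j)$ has density $\psi(x)\psi(y)$. Free slots use only fresh noise, so $\pi_{i^*}(x,y)=\psi(x)\E[k\mid x]\psi^*(y)$. Taking conditional expectations in $\mu x=\sum y_j$ shows that $\E[k\mid x]$ is proportional to $\mu x-78$. Hence $\pi_{i^*}$ is proportional to $\psi^*(x)\psi^*(y)$. This proves \ref{bal}.

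For \ref{win}, write $b=b_0+b_1$ with $b_0\in[3.98,9.02]$ and $|b_1|<0.02$. By the marginals of $\nu_S$ and compactness, there are $\tau$, a slot $j$ with label $\ell$, and a point in the support of $\nu^\tau$ with sum $\mu a$ and $Y_j=b_0$. In \eqref{eq:noise}, fix $\xi_{j-1},\xi_j\in(-0.01,0.01)$ with difference $b_1$, identify $\xi_0$ with $\xi_m$, and let the remaining $m-2$ parameters range over $(-0.01,0.01)$. The resulting points lie in the fiber and have $f_\tau>0$. They fill a translate of one of finitely many $(m-2)$-dimensional parallelepipeds.
\end{proof}

At the other embeddings there is no positivity constraint, and we use a version of the Gaussian waves on regular trees \cite{El09,BS19}.

\begin{lemma}\label{lem:gauss}
Fix $1\le r\le n$. There are numbers $s_i>0$ and $c_\ell=c_{\bar\ell}\in(-1,1)$, and for each shape $\tau$ a centered Gaussian measure with support $V_\tau^r$, such that the following holds. If slot $j$ has a label $\ell$ pointing from $i$ to $i'$, then $x$ and $y_j$ have standard deviations $s_i$ and $s_{i'}$ and correlation $c_\ell$.
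\end{lemma}

\begin{proof}
We first choose the covariances $C_\ell=c_\ell s_is_{i'}$, with $C_{i^*}=0$, so that
\begin{equation}\label{eq:cov}
\sigma_r(\mu_i)s_i^2=4(C_{i^+}+C_{i^-}+C_{i^\circ})\qquad\text{for all }i.
\end{equation}
Start with $C_{r^+}=0$ and $s_{r+1}=1$. For $i=r+1,\dots,r+n$ in turn, put $C_{i^\circ}=0$, solve \eqref{eq:cov} for $C_{i^+}$, and take $s_{i+1}$ so large that $|c_{i^+}|<1$. The last deviation chosen is $s_r$. Now solve \eqref{eq:cov} with $i=r$ for $C_{r^\circ}$. Since $|\sigma_r(\mu_r)|<1$, we have $|c_{r^\circ}|\le1/2$ if $s_r$ is large enough.

For a shape of type $i$, with label $\ell_j$ in slot $j$, we set $y_j=C_{\ell_j}x/s_i^2+\zeta_j$ with $\zeta$ independent of $x$. By \eqref{eq:cov}, we need a Gaussian vector $\zeta$ with support $\{\sum\zeta_j=0\}$ and variances $d_j=(1-c_{\ell_j}^2)s_{i'}^2$. Each $d_j$ is less than the sum of the others, since non-free labels occur four times and $|c_{i^\circ}|\le1/2$. It follows that the $d_j$ are the degrees of a complete graph with positive edge weights. (Put a small weight on every edge, lay the remaining degrees out as arcs of a circle, and match antipodal points.) The Laplacian of this weighted graph is the required covariance matrix.
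\end{proof}

\section{Lattice point argument}\label{sec:lattice}

We now prove Theorem~\ref{thm:lg}. Working with lattice points in all embeddings at once is in the spirit of Lind~\cite{L84}. Gluing finite graphs from nonnegative solutions of matching equations is also a known technique; see Bowen~\cite{Bo03}.

Let $\mathcal O$ be the ring of integers of $K$. Take a positive integer $N$ with $N\mu_i\in\mathcal O$ for all $i$, and put $\Lambda_i=N^i\mathcal O$ for $0\le i\le n$. For a shape $\tau$ of type $i$, let $\Lambda_\tau$ be the set of points of $V_\tau$ with $x\in\Lambda_i$ and with $y_j\in\Lambda_{i'}$ whenever slot $j$ points to $i'$. Through all $n+1$ embeddings, $\Lambda_\tau$ is a full lattice in $V_\tau\times V_\tau^1\times\dots\times V_\tau^n$.

The lattices attached to the slots are nested. The largest of them contains $\mu_i\Lambda_i$ and occurs in at least four slots. Hence for every slot $j$,
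\begin{equation}\label{eq:onto}
\Lambda_\tau\to\Lambda_i\times\Lambda_{i'},\quad(x,y)\mapsto(x,y_j),\quad\text{is onto}.
\end{equation}
Its fibers are cosets of a full lattice $\Lambda'\subset K^{m-2}$.

A \emph{star} is a shape $\tau$ with a point of $\Lambda_\tau$ at which $f_\tau>0$. An \emph{arc} is a triple $e=(\ell,x,y)$, where $\ell$ points from $i$ to $i'$, $x\in\Lambda_i\cap\mathcal I$ and $y\in\Lambda_{i'}\cap\mathcal I$. Its reverse is $\bar e=(\bar\ell,y,x)$. Consider the real vector space generated by symbols $[e]$ subject to $[\bar e]=-[e]$. For a star $S$, let $\partial S$ be the sum of the symbols of its $m$ arcs, and extend $\partial$ linearly to finite combinations of stars. Our aim is a nonzero nonnegative combination $W$ with $\partial W=0$.

For an arc $e$ and $1\le r\le n$, use the numbers from Lemma~\ref{lem:gauss} to define
\[
u_r=\frac{\sigma_r(x)}{s_i},\qquad v_r=\frac{\sigma_r(y)/s_{i'}-c_\ell u_r}{\sqrt{1-c_\ell^2}},\qquad\|e\|^2=\sum_r(u_r^2+v_r^2).
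\]
Reversal acts on $(u_r,v_r)$ by the reflection
\begin{equation}\label{eq:refl}
(u,v)\mapsto\Big(c_\ell u+\sqrt{1-c_\ell^2}\,v,\ \sqrt{1-c_\ell^2}\,u-c_\ell v\Big),
\end{equation}
so $\|\bar e\|=\|e\|$. The number of arcs with $\|e\|\le R$ is at most polynomial in $R$.

The first lemma moves any imbalance into a fixed finite set at polynomial cost. The second gives weights whose imbalance decays faster than any polynomial.

\begin{lemma}\label{lem:push}
There are a finite set $\mathcal E_0$ of arcs and a constant $C$ such that for every arc $e$ there is a finite sum $P_e$ of stars for which $[e]+\partial P_e$ is a sum of at most $C(1+\|e\|)^C$ symbols of arcs in $\mathcal E_0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:real}\ref{win} to $\bar e$ to get a shape, a slot $j$ and a ball. In each $V_\tau^r$, take as a target the conditional mean of the Gaussian vector given that slot $j$ carries $\sigma_r(\bar e)$. If $\bar e$ has coordinates $(u,v)$, then any other slot $l$ of the target has coordinates $(u,\rho v)$, where $\rho$ is the correlation of $\zeta_j$ and $\zeta_l$. We have $|\rho|<1$, as $\sum\zeta_l=0$ is the only linear relation among the $\zeta_l$.

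Since $K\ne\Q$, the lattice $\Lambda'$ is dense in $\R^{m-2}$ under the identity embedding. So the open sets $\Lambda'+B(0,\delta)\times B(0,R)$ exhaust $\R^{m-2}\times\R^{n(m-2)}$ as $R\to\infty$. The quotient by $\Lambda'$ is compact, so a single $R$ suffices. By \eqref{eq:onto}, some point of $\Lambda_\tau$ therefore carries $\bar e$ in slot $j$, lies in the ball, and is within $O(1)$ of all the targets. This is a star $S$, and $[e]+\partial S$ is the sum of the symbols of its other arcs.

Repeat this step once for each of those arcs. Up to an error $O(1)$, each pair $(u_r,v_r)$ then undergoes a reflection \eqref{eq:refl}, a map $(u,v)\mapsto(u,\rho v)$, another reflection, and another such map. This strictly shortens every nonzero vector, because \eqref{eq:refl} does not preserve the line $v=0$. Only finitely many compositions occur. So there is $\kappa<1$ such that $e$ is replaced by at most $50^2$ arcs of norm at most $\kappa\|e\|+O(1)$. After $O(\log(2+\|e\|))$ rounds all norms are $O(1)$.
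\end{proof}

\begin{lemma}\label{lem:poisson}
For $T\ge1$ there are positive weights $W_T$ on the stars with the following properties. For fixed $T$, the weight of a star decays faster than any power of the norms of its arcs. For a fixed star $S$, we have $W_T(S)=\Omega_S(T^{-50n})$. Finally, if $E_T(e)$ is the weighted number of occurrences of the arc $e$, then for every $M$,
\[
|E_T(e)-E_T(\bar e)|=O_M\big(T^{-M}(1+\|e\|)^{-M}\big).
\]
\end{lemma}

\begin{proof}
Let $F_{\tau,T}$ be the product of $f_\tau$ with the densities of the $n$ Gaussian measures of Lemma~\ref{lem:gauss}, each dilated by $T$. Set $W_T=\operatorname{covol}(\Lambda_\tau)F_{\tau,T}$ on $\Lambda_\tau$. The first two properties are clear.

Let $h$ be a Schwartz function on $\R^{m-2}\times\R^{n(m-2)}$, and put $h_T(a,b)=T^{-n(m-2)}h(a,b/T)$. By Poisson summation, for every coset $z_0+\Lambda'$,
\[
\Big|\operatorname{covol}(\Lambda')\sum_{z\in z_0+\Lambda'}h_T(z)-\int h\Big|\le\sum_{\omega\ne0}\big|\hat h(\omega,T\sigma_1\omega,\dots,T\sigma_n\omega)\big|,
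\]
where $\omega$ runs over the dual lattice, which the trace form identifies with a lattice in $K^{m-2}$. A nonzero coordinate of $\omega$ has field norm bounded away from $0$. So the argument of $\hat h$ has length $\Omega(T^{n/(n+1)})$. It is also at least as long as it is for $T=1$. The right side is therefore $O_M(T^{-M})$ times a Schwartz seminorm of $h$, for every $M$.

Apply this to the restriction of $F_{\tau,T}$ to the fiber of \eqref{eq:onto} over $e$. Since $F_{\tau,1}$ is a Schwartz function, the relevant seminorms are $O_M((1+\|e\|/T)^{-M})$, and $1+\|e\|\le T(1+\|e\|/T)$. Now sum over shapes and slots. Up to an error of the required size, $E_T(\ell,x,y)$ equals $\operatorname{covol}(\Lambda_i\times\Lambda_{i'})\,\pi_\ell(x,y)$ times the dilated Gaussian densities of the pairs $(\sigma_rx,\sigma_ry)$. By Lemmas~\ref{lem:real}\ref{bal} and~\ref{lem:gauss}, this product is invariant under reversal.
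\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lg}]
Let $\mathcal V_0$ be the intersection of the image of $\partial$ with the span of the symbols from $\mathcal E_0$. It is finite-dimensional. So there are a nonempty finite set $\mathcal S_0$ of stars and a linear map $Q\colon\mathcal V_0\to\R^{\mathcal S_0}$ with $\partial Q=\mathrm{id}$. These do not depend on $T$.

Fix $M>50n$. Let $W'$ be the restriction of $W_T$ to a finite set of stars containing $\mathcal S_0$. By Lemma~\ref{lem:poisson}, if this set is large enough, then $\partial W'=\sum_ea_e[e]$ with $a_e\ge0$ and $\sum_ea_e(1+\|e\|)^C=O(T^{-M})$. Put $W''=W'+\sum_ea_eP_e$. By Lemma~\ref{lem:push}, the vector $\partial W''$ lies in $\mathcal V_0$ and has size $O(T^{-M})$. On $\mathcal S_0$ we have $W''=\Omega(T^{-50n})$. So for large $T$,
\[
W=W''-Q\partial W''
\]
is finitely supported, nonnegative and nonzero, and $\partial W=0$.

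The equations $\partial W=0$ have integer coefficients, so they have such a solution in even integers. Take $W(S)$ vertices for each star $S$, each with the type and central value of $S$ and with one half-edge for each slot. Pair the half-edges carrying $e$ with those carrying $\bar e$. This gives a finite multigraph satisfying the equations of the theorem. Let $\Gamma$ be a finite simple cover of it.
\end{proof}

\section{Root lattice argument}\label{sec:root}

We use root systems in the manner of Cameron, Goethals, Seidel and Shult~\cite{CGSS76}. An indecomposable integral lattice generated by vectors of squared length $2$ is one of $A_r$, $D_r$, $E_6$, $E_7$, $E_8$. The roots of $A_r$ are the vectors $\mathbf e_i-\mathbf e_j\in\R^{r+1}$, those of $D_r$ are $\pm\mathbf e_i\pm\mathbf e_j\in\R^r$, and $E_r$ has determinant $9-r$ \cite[Chapter 4]{CS99}.

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{c}]
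The all-negative $K_p\mathbin\square K_p$ is $p$-colorable and has top eigenvalue $2$ with multiplicity $(p-1)^2$. Put $\rho=p^2/(2p-1)$. By Theorem~\ref{thm:jp} it remains to prove the following: if $G^\pm$ has $n$ vertices, $\chi(G^\pm)\le p$, and $M=2I-A_{G^\pm}$ is positive semidefinite of rank $r$, then $n\le\rho r$.

Take a counterexample with $n$ least. It is connected, and $n=\lfloor\rho r\rfloor+1$. View the vertices as roots with Gram matrix $M$. Inner product $1$ forces different colors, $-1$ forces equal colors, and $\pm2$ does not occur between distinct vertices. In particular,
\begin{equation}\label{eq:rule}
\text{no root has inner products $1$ and $-1$ with two roots of the same color.}
\end{equation}
We distinguish cases by the lattice generated. The \emph{degree} of a coordinate is the number of our roots that are nonzero there.

\case{$A_r$} A coordinate with only one sign has degree at most $p$. A coordinate with both signs has degree $2$, by \eqref{eq:rule}. So $n\le p(r+1)/2$, which is at most $\rho r$ for $r\ge2p-1$. Suppose $r<2p-1$. If no coordinate has both signs, then $n\le(r+1)^2/4\le\rho r$. Otherwise, deleting the two roots at such a coordinate lowers the rank, so minimality forces $\rho<2$ and $p=3$. Then $r\le4$ and $n\le\min\{\binom{r+1}2,\lfloor(3r+2)/2\rfloor\}\le9r/5$.

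\case{$D_r$} Call two roots \emph{twins} if they have the same support. Twins agree at one coordinate and disagree at the other, and no root has two twins. If twins have the same color, then by \eqref{eq:rule} no other root uses the coordinate where they disagree. Delete one root from each such pair and give that coordinate weight $3$. Weight all other coordinates by their remaining degree. The weights sum to $2n$.

Suppose that coordinate $i$ has weight above $p$. Then two remaining roots $u,v$ at $i$ have the same color, and hence opposite signs at $i$. By \eqref{eq:rule}, every other root at $i$ is a twin of $u$ or $v$. So $p=3$, the weight is $4$, and $u,v$ have twins $u',v'$. The color of $u'$ differs from that of $v$, so at $i$ it agrees with $v$ and disagrees with $u$. Likewise $v'$ disagrees with $v$ at $i$. Each of the two pairs thus agrees at its other coordinate. That coordinate therefore has weight at most $3$ and lies in only one remaining pair. So at most $r/3$ coordinates have weight $4$. We conclude that $2n\le pr$ for $p\ge4$ and $2n\le10r/3$ for $p=3$. In either case $n\le\rho r$.

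\case{$E_r$} Let $e_+$ and $e_-$ count the positive and negative edges. Any two color classes induce an underlying graph with spectral radius at most $2$. It has at most as many edges as vertices, with equality only if it is $2$-regular. Summing over pairs of colors gives $e_-+(p-1)e_+=(p-1)n-\Delta$ for an integer $\Delta\ge0$. So the nonzero eigenvalues $\theta_1\ge\dots\ge\theta_r$ of $M$ satisfy
\[
\sum\theta_i=2n,\quad\sum\theta_i^2=(2p+2)n-2\Delta-2(p-2)e_+,\quad\theta_1\ge\frac{\mathbf1^\T M\mathbf1}n=2p-y,
\]
where $y=2(\Delta+pe_+)/n$.

Suppose $p\ge4$. Since $n>6\rho>3p$,
\[
p^2r-(2p-2)n=2\Delta+2(p-2)e_++\sum(\theta_i-p)^2\ge\tfrac32py+\max\{p-y,0\}^2\ge\tfrac{15}{16}p^2.
\]
For $p\ge5$ this gives $n\le\rho r$, because $r\le8<\frac{15}{16}(2p-1)$. For $p=4$ and $r=6,7,8$ it gives $n\le13,16,18$ respectively, and again $n\le\rho r$.

So $p=3$ and $n=2r-1\ge11$. The numbers $x_i=4-\theta_i$ have sum $2$ and sum of squares $8-2(\Delta+e_+)$, and the product of the nonzero ones is a nonzero integer. The function $f(x)=x^2-x-\log|x|$ is nonnegative, and it is at least $x^2+1$ for $x<0$. We have
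\[
0\le\sum_{x_i\ne0}f(x_i)\le6-2(\Delta+e_+).
\]
Thus $\Delta+e_+\le3$, whence $x_1\le y-2<0$ and $(2-y)^2\le5-2(\Delta+e_+)$. This forces $\Delta+e_+\le2$. If $\Delta\ge1$, then either $\Delta+e_+=1$ and $y\le2/11$, or $\Delta+e_+=2$ and $y\le8/11$. Both violate the last inequality. So $\Delta=0$ and $e_+\le2$.

Now any two classes induce a union of cycles. Counting edges between classes shows that the size of a class minus its number of positive edges is the same for all three. Hence $n\equiv e_+\pmod3$, so $e_+=8-r$, and a class with no positive edge has $r-3$ vertices. Delete such a class. The remaining $r+2$ roots form cycles. A cycle of length $l$ spans a copy of $A_{l-1}$, of determinant $l$, and different cycles are orthogonal. So there are at least two cycles. Every odd cycle has a positive edge, so three cycles would need $12-e_+>r+2$ vertices. Thus there are exactly two. They span a sublattice of full rank, so the product of their lengths is $9-r$ times a square.

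For $r=8$ both lengths are even and the product is $24$. For $r=6$ it is $15$ or $16$. Both cases are impossible. For $r=7$ the lengths must be $3$ and $6$. So the unique positive edge $uu'$ lies in a triangle $uu'w$, and $|u+u'-w|^2=0$. There are two classes that we could have deleted, so two distinct vertices are represented by $u+u'$. This is a contradiction.
\end{proof}

\section{Codes far above the predicted size}\label{sec:large}

We glue copies of a finite configuration along an expander. The configuration adapts de Caen's~\cite{dC00} passage from mutually unbiased bases to equiangular lines. By a theorem of Brito, Dumitriu and Harris~\cite{BDH22}, the incidence matrix of a random bipartite graph with fixed degrees $k,D\ge3$ has second singular value at most $\sqrt{k-1}+\sqrt{D-1}+o(1)$ with high probability.

\begin{proof}[Proof of Theorem~\ref{thm:large}]
If $\chi(G^\pm)\le p$ and $\lambda_1(G^\pm)=\lambda$, then the average degree is at most $q\lambda$ by Lemma~\ref{lem:range}. Applying $(\tr M)^2\le\rank M\cdot\tr M^2$ to $M=\lambda I-A_{G^\pm}$ shows that the predicted limit is at most $1+q/\lambda$.

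Let $h\ge2$ and $k\ge8$ be powers of $2$. Set $t=kh$, $D=k^2/2$, $p=t^3/D$ and $\lambda=k(t+1)$. These values arise from $\beta=-1/(\lambda p+p-1)$ and $\alpha=-(p-1)\beta$. Since $p/\lambda<2h^2/k$, it suffices to prove that $\liminf N_{\alpha,\beta}(d)/d\ge h/3$.

Take $n$ \emph{sites} and disjoint sets $U_1,\dots,U_p$ of size $nk/2$, with union $U$. Join each $U_i$ to the sites by an independent random biregular graph, with degree $k$ on $U_i$ and degree $D$ on the sites. Let $B_i$ be its incidence matrix, with rows indexed by sites, and let $B=(B_1\ \cdots\ B_p)$. The expected number of $4$-cycles in the union of these graphs is $O(1)$. So for large $n$ we may assume that there are $o(n)$ of them, and that the second eigenvalue of each $B_i^\T B_i$ is at most $(\sqrt k+\sqrt D)^2\le k+k^2$.

Fix an additive surjection $\pi\colon\mathbb F_t\to\mathbb F_h$. At each site $\omega$, label the $t^3$ neighbors by $\mathbb F_t^3$. For distinct neighbors $x=(a,b,c)$ and $y=(a',b',c')$, put $\gamma(x,y)=\pi((b+b')(c+c')/(a+a'))$ if $a\ne a'$, and $\gamma(x,y)=0$ otherwise. Let $F_\omega$ be the adjacency matrix on $U\times\mathbb F_h$ that joins $(x,z)$ to $(y,z+\gamma(x,y))$. Define
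\[
M=\lambda I+\sum_\omega F_\omega-\Big(\bigoplus_i(B_i^\T B_i-kI)\Big)\otimes J_h,\qquad M'=M+\frac\alpha{\alpha-\beta}J-A_0,
\]
where $A_0$ is the adjacency matrix of the complete multipartite graph with parts $U_i\times\mathbb F_h$. Away from the $4$-cycles, the off-diagonal entries of $M$ lie in $\{0,1\}$ between parts and in $\{0,-1\}$ within parts. So after deleting $o(n)$ indices, $(\alpha-\beta)M'$ has diagonal entries $1$ and all other entries in $\{\alpha,\beta\}$. Since $|U|=nt^2h$ and $n$ is any large integer, it remains to show that $M'\succeq0$ and $\rank M'\le3|U|$.

Decompose by the characters of $\mathbb F_h$. For a nontrivial character $\phi$, assign to $(a,b,c)$ the vector
\[
t^{-1/2}\big(\phi(\pi(auv+bu+cv))\big)_{u,v\in\mathbb F_t}\oplus\mathbf e_a\in\R^{t^2+t}.
\]
These vectors have squared length $t+1$ and inner products $\phi(\gamma(x,y))$. The $\phi$-block of $M'$ is the sum of their Gram matrices over all sites. It is positive semidefinite, of rank at most $n(t^2+t)\le2|U|/h$. The trivial block has rank at most $|U|$, so the rank bound follows.

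The trivial block of $M$ is $h(k^2+k)I+B^\T B-h\bigoplus_iB_i^\T B_i$. It preserves the vectors that are constant on parts, and by our choice of the $B_i$ it is positive semidefinite on their orthogonal complement, where $M'=M$. The all-ones vector is an eigenvector of both $M$ and $M'-M$ with nonnegative eigenvalues, since $h\le p$. On vectors that are constant on parts and have sum zero, $M'-M$ acts as the scalar $h|U_1|$, which exceeds $\|M\|$ for large $n$. Hence $M'\succeq0$.
\end{proof}

\end{document}
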